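\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\proof}{\noindent{\it Proof:\ }}
\newcommand{\qed}{\hfill $QED$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\hf}{H_{\rm f}}
\newcommand{\pf}{P_{\rm f}}
\newcommand{\Spec}{\mathop{\rm Spec}}
\newcommand{\half}{\tfrac12}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{The $g$-factor of the Pauli-Fierz electron\\ with massless photons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an electron with spin $1/2$, coupled to massless photons, in a weak
uniform magnetic field. Suppose that the only states of lowest energy of the
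free electron form a doublet at total momentum zero, and that the effective
mass is finite. We prove, for arbitrary charge, that orbit and spin then follow
the Landau-Pauli Hamiltonian with a renormalized mass and $g$-factor over a
diverging number of revolutions, and that the same $g$ determines the shift of
the ground state energy. We verify the assumptions, among them the inequality
$E(p)\ge E(0)$, for $\alpha\le1/137$ and ultraviolet cutoffs up to $5mc^2$. At
the physical value of $\alpha$ and cutoff $mc^2$ we prove that
$1.0014<g/2<1.0022$.
\end{abstract}

\section{Introduction and main results}

Quantum electrodynamics gives the electron an anomalous magnetic moment already
in its nonrelativistic version. To order $e^2$, and with the ultraviolet cutoff
removed, one finds $g/2=1+4\alpha/3\pi=1.0031$ \cite{GK,Sp}. Beyond
perturbation theory there are two natural definitions of $g$. One may compare
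the frequencies at which spin and orbit turn in a weak uniform magnetic field.
Or one may follow Luttinger \cite{Lu} and read $g-2$ off the shift of the lowest
energy. Panati, Spohn and Teufel \cite{PST} based the first definition on the
adiabatic decoupling of a two-fold degenerate band, and Hiroshima and Spohn
\cite{HS} proved this degeneracy. Both works need a spectral gap, hence massive
photons, and \cite{HS} also needs a sufficiently small charge. In this paper we
construct the $g$-factor for massless photons, show that the two definitions
agree, and bound its value at the physical charge.

We use units in which $\hbar$, $c$ and the bare mass equal one, and set
$\alpha=e^2/4\pi$. Let $\mathcal F$ be the Fock space over
$L^2(\R^3\times\{1,2\})$, with vacuum $\Omega$, and let
$\HH=\C^2\otimes\mathcal F$. We write $\xi=(k,j)$,
$\int d\xi=\sum_j\int dk$ and $r=|k|$. Photon number, energy and momentum are
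\[
N=\int a^*(\xi)a(\xi)\,d\xi,\qquad
\hf=\int r\,a^*(\xi)a(\xi)\,d\xi,\qquad
\pf=\int k\,a^*(\xi)a(\xi)\,d\xi .
\]
The form factor $\hat\varphi$ is real, rotation invariant and bounded, with
$\int|k||\hat\varphi|^2dk<\infty$. We put $\rho=e\hat\varphi/\sqrt{2r}$, and we
may take $\rho\ge0$ by absorbing its sign in $a(\xi)$. With real polarization
vectors $e_j=e_j(k)$, the vector potential times the charge is
\[
A(x)=\int\rho\,e_j\left(e^{-ik\cdot x}a^*(\xi)+e^{ik\cdot x}a(\xi)\right)d\xi,
\qquad A=A(0).
\]
The strength of the coupling is measured by $M_s=\int\rho^2r^s\,d\xi$. For the
sharp cutoff $\hat\varphi=(2\pi)^{-3/2}\one(r\le\Lambda)$ one has
\begin{equation}\label{sharp}
M_s=\frac{2\alpha}{\pi}\,\frac{\Lambda^{s+2}}{s+2}.
\end{equation}

Let $b>0$ be the charge times the strength of an external field in the
direction $\hat z=(0,0,1)$. The Pauli-Fierz Hamiltonian on $L^2(\R^3)\otimes\HH$
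is
\[
H(b)=\half\left\{\sigma\cdot\left(-i\nabla-A(x)-\tfrac b2\,\hat z\wedge x\right)
\right\}^2+\hf,\qquad \mathcal E(b)=\inf\Spec H(b).
\]
Without external field it is the direct integral over the total momentum $p$ of
\[
H_p=\half\{\sigma\cdot(p-\pf-A)\}^2+\hf,\qquad E(p)=\inf\Spec H_p,
\]
acting on $\HH$. For every $e$ these operators are self-adjoint on the domains
which they have for $A=0$, and the same holds if the photons are given a mass
\cite{Ma,HaS}. In particular, vectors with finitely many photons of bounded
momenta, Schwartz in $x$, form a core. Our first assumptions are
\begin{description}
\item[(A.1)] $E(p)\ge E(0)$ for all $p$, and $E(0)$ is not an eigenvalue of
$H_p$ for $p\ne0$,
\item[(A.2)] $E(0)$ is an eigenvalue of $H_0$ of multiplicity two.
\end{description}
Set $K=H_0-E(0)$ and $u=-\pf-A$, and let $P$ be the projection onto $\ker K$.
The total angular momentum $J$ commutes with $H_0$ and is half-integer. Hence
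$P\HH$ has spin $1/2$, and $\Sigma=2JP$ is a triple of Pauli matrices on $P\HH$.
Let $\Psi\in P\HH$ be a unit vector with $\Sigma_3\Psi=\Psi$. We define
\[
T=\|K^{-1/2}u_3\Psi\|^2,\qquad
T_+=\half\|K^{-1/2}(u_1+iu_2)\Psi\|^2,\qquad
w=\half\big(\Psi,(1-\sigma_3)\Psi\big).
\]
Although $K$ has no gap, (A.1) implies $T\le1/2$ and $T_+\le2T$. Our last
assumption is
\begin{description}
\item[(A.3)] $T<1/2$.
\end{description}
The effective mass and the $g$-factor are then given by
\begin{equation}\label{defg}
\frac1{m^*}=1-2T,\qquad \frac g2=1+2m^*(T_+-w).
\end{equation}
The first formula is the usual second order expression for the curvature of
$E(p)$ at $p=0$. The second one is justified by the theorem below. Let
\[
\Pi=-i\nabla-\half\,\hat z\wedge x,\qquad
h=\frac1{2m^*}\left(\Pi^2-\frac g2\,\Sigma_3\right)
\quad\mbox{on }L^2(\R^3)\otimes P\HH,
\]
and define the unitary operator $U_b$ on $L^2(\R^3)\otimes\HH$ by
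$(U_bf)(x)=b^{3/4}e^{-ix\cdot\pf}f(\sqrt b\,x)$. It scales to the magnetic
length and attaches the photon cloud to the electron.

\begin{theorem}\label{main1}
Let $e$ be arbitrary and suppose (A.1)--(A.3). For every $L\ge1$ there is a
constant $C$ such that, for all sufficiently small $b$, all $t\in\R$, and all
$f\in L^2(\R^3)\otimes P\HH$ with $f=\one(\Pi^2\le L)f$,
\begin{equation}\label{dyn}
\big\|e^{-it(H(b)-E(0))}U_bf-U_be^{-itbh}f\big\|
\le C\,(1+b|t|)\sqrt{b\log(1/b)}\;\|f\|.
\end{equation}
Moreover, as $b\to0$,
\begin{equation}\label{shift}
\mathcal E(b)=E(0)-\frac{|g|-2}{4m^*}\,b+O\big(b^{3/2}\sqrt{\log(1/b)}\big).
\end{equation}
\end{theorem}

Thus the orbit turns with frequency $b/m^*$ and the spin with frequency
$gb/2m^*$, for any number of revolutions that is small compared to
$(b\log(1/b))^{-1/2}$. The ratio of the two frequencies is $g/2$. By
(\ref{shift}) the definition through the energy leads to the same $|g|$. The
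assumptions hold in an explicit range of parameters.

\begin{theorem}\label{main2}
Suppose $M_{-1}\le1/36$ and $M_0\le1/16$. Then (A.1)--(A.3) hold and
$m^*\le2$.
\end{theorem}

By (\ref{sharp}) this covers $\alpha\le1/137$ and $\Lambda\le5$. Next we compare
$g$ with perturbation theory. Let
\[
\epsilon=\max\left\{\half M_{-1},\,M_0,\,\tfrac32M_1\right\},\qquad
a_1=\frac23\,e^2\int\frac{|\hat\varphi(k)|^2}{|k|^2(1+|k|/2)^3}\,dk .
\]

\begin{theorem}\label{main3}
Suppose $\epsilon\le1/430$. Then $1\le m^*\le1+2\epsilon$ and
\[
-57\,\epsilon^2\ \le\ \frac g2-1-a_1\ \le\ 85\,\epsilon^2 .
\]
\end{theorem}

For the sharp cutoff $\epsilon=(\alpha/\pi)\max\{\Lambda,\Lambda^3\}$ and
$a_1=(4\alpha/3\pi)\{1-(1+\Lambda/2)^{-2}\}$. If $\Lambda\le1$, then
$a_1\ge20\epsilon/27$ by concavity, with equality at $\Lambda=1$. Inserting the
numbers we obtain

\begin{corollary}
For the sharp cutoff with $0<\Lambda\le1$ and $0<\alpha\le1/137$ one has $g>2$,
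so that a weak magnetic field lowers the energy. For $\Lambda=1$ and
$\alpha=1/137.036$,
\[
1.0014<g/2<1.0022 .
\]
If $\alpha\to0$ and $\Lambda\to\infty$ with $\alpha\Lambda^6\to0$, then
$(g/2-1)/\alpha\to4/3\pi$.
\end{corollary}

Let us comment on the assumptions and on earlier work. The inequality in (A.1)
was left open in \cite{HS}. Hasler and Siebert \cite{HaS} proved that $H_0$ has
a ground state for any $e$ if the inequality holds for small photon masses.
Chen \cite{Ch} controlled the ground state energy and the effective mass
uniformly in an infrared cutoff, for sufficiently small $\alpha$, by a
renormalization group analysis. The spinless case is treated in
\cite{BCFS,FP}, and large cutoffs are studied in \cite{Fu}. Again for
sufficiently small $\alpha$, Bach et al.\ \cite{BCFFS} derived the effective
dynamics of a spinless electron in a slowly varying electrostatic potential, and
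Amour et al.\ \cite{AFGG} studied the existence of ground states in a fixed
magnetic field. We know of no earlier proof of (\ref{shift}), of (\ref{dyn}) at
arbitrary charge, or of a nonperturbative numerical bound on $g$.

We do not claim that (A.1)--(A.3) hold for every charge, and the cutoff is not
removed at fixed $\alpha$. Radiation damping, which is expected at times of
order $b^{-2}$, lies beyond the range of (\ref{dyn}). The measured value is
$g/2=1.00116$. At $\Lambda=1$ the model therefore reproduces $g$ to about one
part in a thousand, while it provably overestimates the anomaly.

Our strategy is as follows. If no change of the total momentum can lower the
energy, the velocity $u$ is relatively form bounded with a universal constant.
This is the observation behind the infrared bounds of \cite{HaS}. We apply the
pull-through formula not only to ground states but also to vectors
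$(K+\lambda)^{-1}\zeta$, and integrate over $\lambda$. This gives a closed
inequality for $\|K^{-1/2}\zeta\|$, which takes the place of both the spectral
gap and the renormalization group (Section 2). The operator $h$ arises as in the
$k\cdot p$ method of Luttinger and Kohn \cite{LK}, with a corrector regularized
as in Kipnis and Varadhan \cite{KV} (Section 3). For small $M_{-1}$ and $M_0$
all constants are explicit (Section 4). There we also use the bound on the
degeneracy through the vacuum overlap from \cite{HS}, and Kramers' theorem
\cite{LMS}.

\section{Infrared properties}

\subsection{Pull-through bounds}

As an auxiliary device we allow a photon mass $\mu\in[0,1]$. Let
$\omega=\sqrt{r^2+\mu^2}$ and $\hf^\mu=\int\omega\,a^*a\,d\xi$, with $\rho$
unchanged. We consider
\[
\mathsf H=\half(\sigma\cdot u)^2+\hf^\mu,\qquad u=\mathsf p-\pf-A,
\]
in two cases. Either $\mathsf p$ is a vector in $\R^3$ and $\mathsf H$ acts on
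$\HH$, or $\mathsf p=\sqrt b\,\Pi$ and $\mathsf H$ acts on
$L^2(\R^3)\otimes\HH$. For $\mu=0$ these are $H_p$ and $U_b^*H(b)U_b$. Set
\[
K=\mathsf H-\inf\Spec\mathsf H,\qquad K_q=K-q\cdot u+\half q^2,\quad q\in\R^3 .
\]
The passage from $K$ to $K_q$ replaces $\mathsf p$ by $\mathsf p-q$. We say that
$\mathsf H$ is {\it at rest} if $K_q\ge0$ for all $q$. In the first case this
means that $\mathsf p$ minimizes the ground state energy. In the second case it
is always true, since $K_q$ is unitarily equivalent to $K$. Under (A.1) the
operator $H_0$ is at rest, and our notation agrees with that of Section 1.

The commutation relations give
\begin{equation}\label{comm}
a(\xi)u=(u-k)a(\xi)-\rho\,e_j
\end{equation}
and the pull-through formula
\begin{equation}\label{pull}
(K_k+\omega)a(\xi)\psi=a(\xi)K\psi+\rho\,G\psi,\qquad
G=e_j\cdot u+S,\quad S=-\tfrac i2\,\sigma\cdot(k\wedge e_j).
\end{equation}
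Here $\psi$ is in the domain of $K$ and $a(\xi)K\psi$ is a vector for almost
every $\xi$. As usual, (\ref{pull}) is first checked against the core, and then
holds as an identity of vectors for almost every $\xi$. Note that $\|S\|=r/2$.
Completing the square in $\hf+\half(\sigma\cdot u)^2-\half u^2$, for
$\mathsf p=p$, one finds
\begin{equation}\label{apriori}
u^2\le2H_p+\half M_1 .
\end{equation}
Together with $|\pf|\le\hf\le H_p$ this shows that $E(p)\to\infty$ as
$|p|\to\infty$. We shall write
\[
\Delta=r+\half r^2,\qquad R_\lambda=(K_k+r+\lambda)^{-1},\quad\lambda\ge0 .
\]

\begin{lemma}\label{rest}
Let $\mathsf H$ be at rest and let $n\in\R^3$ be a unit vector. Then
\begin{equation}\label{vel}
\big\|R_\lambda^{1/2}\,n\cdot(u-k)\,R_\lambda^{1/2}\big\|
\le\{2(r+\lambda)\}^{-1/2},
\end{equation}
\begin{equation}\label{comp}
K\le\frac\Delta r\,(K_k+r),\qquad K\le2K_k+r^2,\qquad K_k\le2K+r^2 .
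\end{equation}
If $P$ is the projection onto $\ker K$, then $PuP=0$ and
$T:=\sup_n\|K^{-1/2}n\cdot u\,P\|^2\le1/2$.
\end{lemma}
\proof
We have $0\le K_{k\pm sn}=K_k\mp s\,n\cdot(u-k)+s^2/2$. The choice
$s^2=2(r+\lambda)$ gives (\ref{vel}). For $0<\vartheta<1$,
\[
K_k=(1-\vartheta)K+\vartheta K_{k/\vartheta}-\half r^2(\vartheta^{-1}-1).
\]
The first two bounds in (\ref{comp}) follow with $\vartheta=r/(2+r)$ and
$\vartheta=1/2$, and the third from $K_k+K_{-k}=2K+r^2$. Finally (\ref{vel}) at
$k=0$ gives $\|(K+\lambda)^{-1/2}n\cdot u\,P\|^2\le1/2$, and we let
$\lambda\to0$.
\qed

For $H_0$ under (A.1) and (A.2), this $T$ is the one of Section 1, by rotation
invariance. The first bound in (\ref{comp}) implies
\begin{equation}\label{uP}
\|R_0^{1/2}\,n\cdot u\,P\|^2\le T\Delta/r .
\end{equation}

Now let $\mu=0$. For a vector $\zeta$ we put $\chi_\lambda=(K+\lambda)^{-1}\zeta$.
Then (\ref{pull}) reads
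\begin{equation}\label{pullchi}
a(\xi)\chi_\lambda=R_\lambda\big(a(\xi)\zeta+\rho\,G\chi_\lambda\big).
\end{equation}
By the spectral theorem, for $\delta\ge0$,
\begin{equation}\label{int}
\int_\delta^\infty\|\chi_\lambda\|^2d\lambda=\|(K+\delta)^{-1/2}\zeta\|^2,\qquad
\int_\delta^\infty R_\lambda^2\,d\lambda=R_\delta,
\end{equation}
and $\|K^{1/2}\chi_\lambda\|\le\|(K+\delta)^{-1/2}\zeta\|$ for
$\lambda\ge\delta$. We set
$\tn F^2=\int_0^\infty d\lambda\int d\xi\,\|F(\lambda,\xi)\|^2$ and
\[
\eta=\sqrt{T(M_{-1}+\half M_0)}+\half\sqrt{M_0},\qquad
\theta=\sqrt{M_{-1}+\tfrac14M_0}+\half\sqrt{M_0}.
\]
We also need $I(\lambda)=\int\rho^2(r+\lambda)^{-2}d\xi$, which satisfies
$\int_0^\infty I(\lambda)d\lambda=M_{-1}$.

\begin{lemma}\label{bounds}
Let $\mathsf H$ be at rest and $\mu=0$. Every unit vector $\Psi\in\ker K$
satisfies
\begin{equation}\label{aPsi}
\|R_0^{-1/2}a(\xi)\Psi\|\le\rho\big(\sqrt{T\Delta/r}+\half\sqrt r\big),\qquad
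\|N^{1/2}\Psi\|^2\le\int\|R_0^{-1/2}a(\xi)\Psi\|^2\frac{d\xi}r\le\eta^2 .
\end{equation}
Every $\psi$ in the form domain of $K$ satisfies
\begin{equation}\label{RG}
\Big(\int\rho^2\|R_\lambda G\psi\|^2d\xi\Big)^{1/2}
\le\Big\{\half I(\lambda)\|K^{1/2}\psi\|^2
+(\half M_{-1}+\tfrac14M_0)\|\psi\|^2\Big\}^{1/2}+\half\sqrt{M_0}\,\|\psi\| .
\end{equation}
This remains true if all integrals, including $I$ and $M_s$, are restricted to a
ball $r<\kappa$. If $\zeta$ is in the range of $K^{1/2}$, then
\begin{equation}\label{theta}
\tn{\rho R_\lambda G\chi_\lambda}\le\theta\,\|K^{-1/2}\zeta\| .
\end{equation}
\end{lemma}
\proof
Since $a(\xi)\Psi=\rho R_0G\Psi$ and $R_0\le1/r$, (\ref{aPsi}) follows from
(\ref{uP}). As $e_j\cdot k=0$, (\ref{vel}) gives
\begin{equation}\label{Gpoint}
\|R_\lambda^{1/2}\,e_j\cdot u\,\psi\|^2
\le\frac{(\psi,(K-k\cdot u+\Delta+\lambda)\psi)}{2(r+\lambda)} .
\end{equation}
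We multiply by $\rho^2/(r+\lambda)$ and integrate. The term $k\cdot u$ is odd in
$k$ and drops out, and $(\Delta+\lambda)(r+\lambda)^{-2}\le r^{-1}+\half$. With
$\|R_\lambda S\|\le1/2$ this proves (\ref{RG}). For (\ref{theta}) we take the
$L^2(d\lambda)$ norm of (\ref{RG}) with $\psi=\chi_\lambda$ and use
(\ref{int}).
\qed

\subsection{Compactness}

For $\kappa\in[0,1]$ let $\Gamma_\kappa$ be the projection onto the states
without photons in $r<\kappa$. Thus $\Gamma_0=1$. The next lemma is a variant of
the compactness arguments in \cite{GLL,HaS}.

\begin{lemma}\label{compact}
Let $\mathsf H_n$ be operators at rest, with masses $\mu_n$ and bounded ground
state energies. Let $\psi_n$ be a unit vector in the spectral subspace
$K\le\lambda_n$ of $\mathsf H_n$, where $\lambda_n\to0$ and
$0<\lambda_n\le\max\{\kappa,\mu_n\}^2$. Then for each $\vartheta>0$ there is a
projection $Q$ of finite rank on $\HH$ such that
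$\limsup_n\|(1-Q)\Gamma_\kappa\psi_n\|\le\vartheta$.
\end{lemma}
\proof
On $r\ge\kappa$ we have $\omega\ge\sqrt{\lambda_n}$. Since
$\hf^\mu\le\mathsf H$,
\[
\int_{r\ge\kappa}\omega^{-2}\|a(\xi)K\psi_n\|^2d\xi
\le\lambda_n^{-3/2}(K\psi_n,\mathsf H_nK\psi_n)\le C\lambda_n^{1/2}.
\]
By (\ref{pull}), up to an error which tends to zero in $L^2(r\ge\kappa)$,
\[
a(\xi)\psi_n=\rho\,e_j\cdot Y_n(k),\qquad
Y_n(k)=(K_k+\omega)^{-1}\big(u-k+\tfrac i2\,k\wedge\sigma\big)\psi_n .
\]
Lemma \ref{rest} and $\lambda_n\le\omega$ give $\|Y_n(k)\|^2\le C(1+1/r)$, which
is integrable against $\rho^2d\xi$. On compact sets not containing $k=0$,
(\ref{vel}) shows that $K_{k'}+\omega(k')$ differs from $K_k+\omega(k)$ by a form
of relative size at most $C|k-k'|$. Hence the $Y_n$ are uniformly Lipschitz
there.

We divide a large spherical shell in $r\ge\kappa$ into small cells and
approximate $Y_n$ by a constant on each cell. Let $Q_1$ be the projection in the
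one-photon space onto the span of the components of $\rho\,e_j$, restricted to
the cells. It has finite rank, and
$\limsup_n(\psi_n,d\Gamma(\one(r\ge\kappa)-Q_1)\psi_n)$ can be made as small as
we please. Moreover $(\psi_n,d\Gamma(Q_1)\psi_n)$ is bounded. Since
$\Gamma_\kappa-\Gamma(Q_1)\le d\Gamma(\one(r\ge\kappa)-Q_1)$, we may take
$Q=\Gamma(Q_1)\one(N\le n_0)$ with $n_0$ large.
\qed

\begin{lemma}\label{exist}
For every $e$ there is a $p$ such that $\inf_qE(q)$ is an eigenvalue of $H_p$.
\end{lemma}
\proof
For $\mu>0$ let $p_\mu$ minimize the ground state energy of
$H_p+\hf^\mu-\hf$. The $p_\mu$ are bounded. The minimal energies tend to
$\inf_qE(q)$ as $\mu\to0$, as one sees by testing with vectors from the core.
Choose unit vectors $\psi_\mu$ in the spectral subspaces $K\le\mu^2$. By Lemma
\ref{compact} with $\kappa=0$, a subsequence of $(p_\mu,\psi_\mu)$ converges to
some $(p,\psi)$ with $\|\psi\|=1$. By (\ref{apriori}) and lower semicontinuity,
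$(\psi,H_p\psi)\le\inf_qE(q)$.
\qed

\subsection{Resolvent bounds}

In this subsection and in Section 3 we assume (A.1)--(A.3), and $K$, $u$, $P$
refer to $H_0$. We write $P^\perp=1-P$ and $\ell(\lambda)=\log(1/\lambda)$.

\begin{lemma}\label{log}
Let $X_j=(K+\delta)^{-1}u_jP$ with $0<\delta\le1/2$. Then
\[
\|X_j\|^2+\|(K+\delta)^{-1/2}P^\perp\sigma_3P\|^2
+\|(K+\delta)^{-1/2}P^\perp u_iX_j\|^2\le C\ell(\delta).
\]
\end{lemma}
\proof
Fix $\kappa\in(0,1]$. Unit vectors in the spectral subspaces $0<K\le1/n$ tend to
zero weakly, so Lemma \ref{compact} shows that
$\|\Gamma_\kappa\one(0<K\le\lambda)\|\le1/2$ for some $\lambda>0$. For
$\chi\in P^\perp\HH$ it follows that
$\|\chi\|\le\|(1-\Gamma_\kappa)\chi\|+\half\|\chi\|+\lambda^{-1/2}\|K^{1/2}\chi\|$,
and therefore
\[
\|\chi\|\le2\Big(\int_{r<\kappa}\|a(\xi)\chi\|^2d\xi\Big)^{1/2}
+C_\kappa\|K^{1/2}\chi\| .
\]
We choose $\kappa$ so small that the right side of (\ref{RG}), restricted to
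$r<\kappa$, is at most $I(\lambda)^{1/2}\|K^{1/2}\psi\|+\frac14\|\psi\|$. Then
(\ref{pullchi}) yields, for $\zeta\in P^\perp\HH$,
\begin{equation}\label{point}
\|\chi_\lambda\|^2\le C\int_{r<1}\|R_\lambda a(\xi)\zeta\|^2d\xi
+C(1+I(\lambda))\|K^{1/2}\chi_\lambda\|^2 .
\end{equation}
Take $\lambda_0>0$ with $C\int_0^{\lambda_0}(1+I)\,d\lambda\le1/2$. We integrate
over $\delta\le\lambda\le\lambda_0$, and use
$\|\chi_\lambda\|\le\|\zeta\|/\lambda$ for $\lambda\ge\lambda_0$. By (\ref{int})
the last term of (\ref{point}) is absorbed on the left, so that
\begin{equation}\label{closed}
\|(K+\delta)^{-1/2}\zeta\|^2\le C\|\zeta\|^2
+C\int_{r<1}\|R_\delta^{1/2}a(\xi)\zeta\|^2d\xi .
\end{equation}

Since $\hat\varphi$ is bounded, $I(\delta)$ and
$\int_{r<1}\rho^2r^{-1}(r+\delta)^{-1}d\xi$ are at most $C\ell(\delta)$. Let
$\Psi'$ be any unit vector in $P\HH$ and let $r<1$. By (\ref{aPsi}),
$\|R_\delta^{-1/2}a(\xi)\Psi'\|^2\le C\rho^2(r+\delta)/r$. Hence (\ref{comm}) and
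(\ref{vel}) give
\begin{equation}\label{auPsi}
\|R_\delta^{1/2}a(\xi)u_j\Psi'\|^2\le C\rho^2/r .
\end{equation}
Put $\chi=X_j\Psi'$. As $\|K^{1/2}\chi\|^2\le1/2$, (\ref{point}) shows that
$\|\chi\|^2\le C\ell(\delta)$.

Next, $\|a(\xi)\Psi'\|^2\le C\rho^2/r$. Thus vectors in $P\HH$ and in
$\sigma_3P\HH$ of bounded norm contribute at most $C\ell(\delta)$ to the integral
in (\ref{closed}). This proves the second bound. For the third, note that
$\|Pu_i\chi\|\le1/2$, and that $\|u_i\chi\|^2\le C\ell(\delta)$ by
(\ref{apriori}). From (\ref{pullchi}), (\ref{auPsi}), (\ref{Gpoint}) and
(\ref{comp}),
\[
\|R_\delta^{-1/2}a(\xi)\chi\|^2\le C\rho^2\big(r^{-1}+\ell(\delta)\big).
\]
By (\ref{comm}) and (\ref{vel}) it follows that
$\|R_\delta^{1/2}a(\xi)u_i\chi\|^2\le C\rho^2(r+\delta)^{-1}(r^{-1}+\ell(\delta))$.
The integral of this over $r<1$ is at most $C\ell(\delta)$, and (\ref{closed})completes the proof.
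\qed

\section{Weak magnetic field}

\subsection{Comparison of resolvents}

Since $[\Pi_1,\Pi_2]=i$, we have $(\sigma\cdot\Pi)^2=\Pi^2-\sigma_3$ and
$\Pi^2\ge1$. Therefore
\begin{equation}\label{Db}
D_b:=b^{-1}\big(U_b^*H(b)U_b-E(0)\big)
=b^{-1}K+b^{-1/2}\,\Pi\cdot u+\half(\Pi^2-\sigma_3).
\end{equation}
Let $T_{ij}=(K^{-1/2}u_iP)^*K^{-1/2}u_jP$. By rotation covariance,
\[
T_{ij}=T\delta_{ij}+i(T-T_+)\sum_l\varepsilon_{ijl}\Sigma_l,\qquad
P\sigma P=(1-2w)\Sigma .
\]
Comparing with (\ref{defg}) we see that
\begin{equation}\label{hform}
h=\half\Pi^2-\half P\sigma_3P-\sum_{i,j}\Pi_i\Pi_jT_{ij}.
\end{equation}
On $\Sigma_3=1$ the bottom of $h$ is $w-T_+$, and on $\Sigma_3=-1$ it is
$1-w-2T+T_+$. In particular $h\ge-1$.

To compare $D_b$ with the fibers $H_p$ we use coherent states, in the following
form. Let $\tilde\Pi_1,\tilde\Pi_2$ be a canonical pair on an auxiliary space
with $[\tilde\Pi_1,\tilde\Pi_2]=-i$, and let $\tilde\Pi_3=0$. Let
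$V\psi=\psi\otimes\gamma_0$, where $\gamma_0$ is the normalized ground state of
$\tilde\Pi^2$. The components of $q=\Pi+\tilde\Pi$ commute, and $V^*qV=\Pi$,
$V^*q^2V=\Pi^2+1$. Hence
\begin{equation}\label{coh}
0\le V^*\big(H_{\sqrt b\,q}-E(0)\big)V=b\big(D_b+\half(1+\sigma_3)\big)
\le b(D_b+1).
\end{equation}
We set $\RR_b=(D_b+2)^{-1}$ and $\RR=(h+2)^{-1}$, and
$\|\phi\|_s=\|(\Pi^2)^{s/2}\phi\|$. A polynomial of degree $s$ in $\Pi$ is
bounded with respect to $\|\cdot\|_s$.

\begin{lemma}\label{dual}
For $\phi\in L^2(\R^3)$, $\zeta\in\HH$ and $\lambda\ge0$,
\[
\|\RR_b^{1/2}(\phi\otimes\zeta)\|
\le C\,\|(K+\lambda)^{-1/2}\zeta\|\,
\big(\sqrt b\,\|\phi\|_1+\sqrt\lambda\,\|\phi\|\big).
\]
\end{lemma}
\proof
Let $v=b(1+q^2)+\lambda$. By (\ref{comp}),
$(K+\lambda)/v\le2b^{-1}(H_{\sqrt b\,q}-E(0))+1$. So (\ref{coh}) gives
$\|v^{-1/2}(K+\lambda)^{1/2}V\psi\|^2\le2(\psi,(D_b+2)\psi)$. Now apply the
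Schwarz inequality to $(V\phi\otimes\zeta,V\psi)$, using
$\|v^{1/2}V\phi\|^2\le3b\|\phi\|_1^2+\lambda\|\phi\|^2$.
\qed

\begin{lemma}\label{resolvent}
Let $P_\delta=\one(b\Pi^2\le\delta)\otimes P$. For $b\le\delta\le1/2$,
\[
\|(\RR_b-\RR)P_\delta\|\le C\sqrt{\delta\,\ell(\delta)}.
\]
\end{lemma}
\proof
Let $f=P_\delta f$, so that $\sqrt b\,\|f\|_{s+1}\le\sqrt\delta\,\|f\|_s$. With
$X_j$ from Lemma \ref{log} put $F=f-\sqrt b\sum_j\Pi_jX_jf$. Since
$u_jP-KX_j=\delta X_j$, (\ref{Db}) and (\ref{hform}) give
\begin{align*}
(D_b+2)F-(h+2)f
={}&b^{-1/2}\delta\sum_j\Pi_jX_jf+\sum_{i,j}\Pi_i\Pi_j(T_{ij}-Pu_iX_j)f\\
&-P^\perp\Big(\half\sigma_3+\sum_{i,j}\Pi_i\Pi_ju_iX_j\Big)f\\
&-\sqrt b\,\big(\half\Pi^2-\half\sigma_3+2\big)\sum_j\Pi_jX_jf .
\end{align*}
Each term is a finite sum of product vectors. We have
\[
\frac{\delta^2}{s(s+\delta)^2}\le\frac1s-\frac1{s+\delta}
=\int_0^\delta\frac{d\lambda}{(s+\lambda)^2},\qquad s>0 .
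\]
Hence Lemma \ref{log} shows that $\|K^{-1/2}\delta X_j\|^2$ and
$\|T_{ij}-Pu_iX_j\|$ are at most $C\delta\ell(\delta)$.

We now apply $\RR_b$. The first term is estimated by Lemma \ref{dual} with
$\lambda=0$, and the third by Lemma \ref{dual} with $\lambda=\delta$ together
with Lemma \ref{log}. The second and fourth terms, and $F-f$, are estimated in
norm. Each is at most $C\sqrt{\delta\ell(\delta)}\,\|f\|_2$. By (A.3),
$\|f\|_2\le C\|(h+2)f\|$. Thus
$\|f-\RR_b(h+2)f\|\le C\sqrt{\delta\ell(\delta)}\,\|(h+2)f\|$. This is the claim,
because $h$ commutes with $P_\delta$.
\qed

The bottom of $h$ is $(2-|g|)/4m^*$, and it is reached within $\Pi^2\le2$. So
Lemma \ref{resolvent} with $\delta=2b$ gives
\begin{equation}\label{upper}
\|\RR_b\|\ge\|\RR\|-C\sqrt{b\ell(b)} .
\end{equation}
In particular $\lambda_b:=\inf\Spec D_b\in[-1,1]$ for small $b$. For the reverse
inequality we must exclude that the energy is lowered by states which contain
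many soft photons.

\begin{lemma}\label{approx}
There are unit vectors $\psi_b$ with $(\psi_b,(D_b-\lambda_b)\psi_b)\le b$ and
$\lim_{b\to0}\|P_\delta\psi_b\|=1$ for every $\delta>0$.
\end{lemma}
\proof
Let $\mathsf H=U_b^*H(b)U_b+\hf^\mu-\hf$, which is at rest. We choose
$0<\mu\le b/2$ so small that $\inf\Spec\mathsf H\le\mathcal E(b)+b^2/2$. Let
$\psi_b$ be a unit vector in the spectral subspace
$\mathsf H\le\inf\Spec\mathsf H+\mu^2$. It has the first property. By Lemma
\ref{compact}, along any sequence $b\to0$, the norm $\|(1-Q)\psi_b\|$ is
eventually as small as we please for a suitable $Q$ of finite rank on $\HH$.

For such a $Q$ and any $\delta'>0$,
\begin{equation}\label{unif}
\lim_{\lambda\to0}\ \sup_{p^2\ge\delta'}\|Q\,\one(H_p-E(0)\le\lambda)\|=0 .
\end{equation}
Otherwise there would be $p_n\to p\ne0$ and unit vectors $\phi_n$ with
$(\phi_n,H_{p_n}\phi_n)\to E(0)$ and a nonzero weak limit. Here we used that
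$E(p)\to\infty$. The limit would be an eigenvector of $H_p$ with eigenvalue
$E(0)$, contrary to (A.1).

By (\ref{coh}), the expectation of $H_{\sqrt b\,q}-E(0)$ in $V\psi_b$ is at most
$3b$. Together with (\ref{unif}) this implies
\begin{equation}\label{smallq}
\|\one(bq^2\ge\delta')V\psi_b\|\to0\quad\mbox{for every }\delta'>0 .
\end{equation}
On $bq^2<\delta'$ we have $K\le2(H_{\sqrt b\,q}-E(0))+\delta'$. Therefore
$\|\one(K>\lambda)\psi_b\|\to0$ for every $\lambda>0$. Since
$\|\one(0<K\le\lambda)Q\|\to0$ as $\lambda\to0$, we obtain
$\|P^\perp\psi_b\|\to0$.

It remains to show that $\phi=\one(b\Pi^2>\delta)\psi_b$ tends to zero. We have
$\|(q^2-\Pi^2)V\phi'\|\le C\|\phi'\|_1$ for any $\phi'$. Taking
$\phi'=(\Pi^2)^{-1}\phi$ gives
$\|\one(bq^2<\delta')V\phi\|\le\delta'/\delta+C\sqrt{b/\delta}$. Since
$\|\phi\|^2=(V\phi,V\psi_b)$, (\ref{smallq}) yields
$\limsup\|\phi\|^2\le\delta'/\delta$, and $\delta'$ is arbitrary.
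\qed

\subsection{Proof of Theorem \ref{main1}}

Let $f=P_{Lb}f$. We differentiate $e^{-i(t-s)D_b}\RR_b\,e^{-ish}\RR f$ in $s$ and
find
\[
\big(\RR_b\,e^{-ith}-e^{-itD_b}\RR_b\big)\RR f
=i\int_0^te^{-i(t-s)D_b}(\RR-\RR_b)e^{-ish}f\,ds .
\]
By Lemma \ref{resolvent} with $\delta=Lb$ it follows that
\[
\|(e^{-ith}-e^{-itD_b})\RR^2f\|\le C(1+|t|)\sqrt{b\ell(b)}\,\|f\| .
\]
On the range of $P_{Lb}$ the operator $\RR^2$ has a bounded inverse. Replacing
$t$ by $bt$ proves (\ref{dyn}).

Next let $z=\|\RR_b\|=(\lambda_b+2)^{-1}\ge1/3$. The vectors of Lemma
\ref{approx} satisfy $\|(\RR_b-z)\psi_b\|\le\sqrt b$. By the adjoint of the
estimate in Lemma \ref{resolvent},
\begin{equation}\label{quasi}
\|(\RR-z)P_\delta\psi_b\|\le C\sqrt{\delta\ell(\delta)}+\sqrt b,\qquad
b\le\delta\le1/2 .
\end{equation}
Choose $L$ such that $\RR\le1/6$ on $\Pi^2>L$. For a fixed small $\delta$ and
small $b$, (\ref{quasi}) gives $\|(P_\delta-P_{Lb})\psi_b\|\le1/2$. Hence
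$\|P_{Lb}\psi_b\|\ge1/2$ by Lemma \ref{approx}. Now (\ref{quasi}) with
$\delta=Lb$ shows that $z$ is within $C\sqrt{b\ell(b)}$ of $\Spec\RR$. Combined
with (\ref{upper}) this gives
$\lambda_b=(2-|g|)/4m^*+O(\sqrt{b\ell(b)})$, which is (\ref{shift}).
\qed

\section{Physical charge}

Let $P_0$ be the projection onto $\C^2\otimes\Omega$. If $P_0\phi=0$, then
$\|\phi\|^2\le\int\|a(\xi)\phi\|^2d\xi$. More precisely,
\begin{equation}\label{sandwich}
0\le\|\phi\|^2-\int\|P_0a(\xi)\phi\|^2d\xi
\le\half\int\|(1-P_0)a(\xi)\phi\|^2d\xi .
\end{equation}

\subsection{Proof of Theorem \ref{main2}}

Let $p$ be any point at which $\inf_qE(q)$ is an eigenvalue of $H_p$. Such
points exist by Lemma \ref{exist}. Then $H_p$ is at rest, and we use the
notation of Section 2.1. From $T\le1/2$ and the hypothesis,
\[
\eta\le\sqrt{\tfrac1{72}+\tfrac1{64}}+\tfrac18<0.3,\qquad
\theta\le\sqrt{\tfrac1{36}+\tfrac1{64}}+\tfrac18=\tfrac13 .
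\]
By (\ref{aPsi}), $\|(1-P_0)P\|\le\eta<1$. So $P_0$ is injective on $P\HH$, and
$\dim P\HH\le2$. Let $\mathcal C$ be complex conjugation of the spinor and of the
photon wave functions in momentum space. Then $i\sigma_2\mathcal C$ is
antiunitary, commutes with $u$, reverses $\sigma$, and has square $-1$. It
commutes with $H_p$, so $\dim P\HH$ is even \cite{LMS}. Hence $\dim P\HH=2$ and
\begin{equation}\label{PP0}
\|P-P_0\|\le\eta .
\end{equation}

Let $\Psi\in P\HH$ and $n\in\R^3$ be unit vectors, and let
$\zeta=n\cdot u\,\Psi$. Since $P\chi_\lambda=0$, (\ref{PP0}) gives
$(1-\eta^2)\|\chi_\lambda\|^2\le\int\|a(\xi)\chi_\lambda\|^2d\xi$. We integrate
over $\lambda$ and use (\ref{pullchi}), (\ref{int}) and (\ref{theta}):
\[
\sqrt{1-\eta^2}\;\|K^{-1/2}\zeta\|
\le\Big(\int\|R_0^{1/2}a(\xi)\zeta\|^2d\xi\Big)^{1/2}+\theta\,\|K^{-1/2}\zeta\| .
\]
By (\ref{comm}), $a(\xi)\zeta=n\cdot(u-k)a(\xi)\Psi-\rho\,(n\cdot e_j)\Psi$. The
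average of $(n\cdot e_j)^2$ over $j$ and the directions of $k$ is $1/3$. So
(\ref{vel}) and (\ref{aPsi}) bound the first term on the right by
$\eta/\sqrt2+\sqrt{M_{-1}/3}$. Since $T$ is known to be finite,
\begin{equation}\label{Tsmall}
\sqrt{2T}\le\frac{\eta+\sqrt{2M_{-1}/3}}{\sqrt{1-\eta^2}-\theta}
\le\frac{0.437}{0.62}<\frac1{\sqrt2}.
\end{equation}

Suppose that $p-q$, with $q\ne0$, is a second such point, and let $\Psi'$ be a
unit vector with $K_q\Psi'=0$. Lemma \ref{rest} at $p-q$ gives
$(\Psi',(u-q)\Psi')=0$, whence $\|K^{1/2}\Psi'\|^2=q^2/2$. Applying $P$ to
$K_q\Psi'=0$ we obtain
\[
\half q^2\|P\Psi'\|=\|P\,q\cdot u\,\Psi'\|\le|q|\sqrt T\,\|K^{1/2}\Psi'\|,
\]
that is, $\|P\Psi'\|\le\sqrt{2T}<0.71$. On the other hand, choose a unit vector
$\Psi\in P\HH$ such that $P_0\Psi$ is a positive multiple of $P_0\Psi'$. Both
vectors have a component of norm at most $0.3$ orthogonal to the vacuum. Thus
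$|(\Psi,\Psi')|\ge1-2(0.3)^2=0.82$, which is a contradiction.

So the point $p$ is unique, and by rotation invariance $p=0$. This proves (A.1)
and (A.2). Finally (\ref{Tsmall}) gives $T<1/4$, hence (A.3) and $m^*\le2$.
\qed

\subsection{Proof of Theorem \ref{main3}}

We have $M_{-1}\le2\epsilon$, $M_0\le\epsilon$, $M_1\le\frac23\epsilon$ and
$\sqrt\epsilon\le0.0483$. Theorem \ref{main2} applies, and
$\theta\le2\sqrt\epsilon$. We work at $p=0$, with $\Psi$ as in Section 1 and
$s=1-2w$. We shall use the following facts.

The restriction of $P_0$ to $P\HH$ commutes with rotations. It is therefore $c$
times an isometry which carries $\Sigma$ to $\sigma$, with
$1-\eta^2\le c^2\le1$. In particular $P_0(1-\sigma_3)\Psi=0$, so that
$w\le\eta^2$. Space reflection commutes with $K$ and $\sigma$, fixes the vacuum,
and reverses $u$. Hence $P\HH$ is even under it. The vacuum as a trial state
gives $E(0)\le M_0/2$. Thus (\ref{apriori}) and rotation invariance show that,
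for real unit vectors $n$,
\[
\|n\cdot u\,P\|^2\le\tfrac13(M_0+\half M_1)\le\nu^2,\qquad
\nu:=\tfrac23\sqrt\epsilon .
\]
We set $d=\max\{\sqrt T,\sqrt{T_+},0.9\sqrt\epsilon\}$. Then
\begin{equation}\label{etanu}
\sqrt w\le\eta\le\sqrt{2.5\,\epsilon}\;d+\half\sqrt\epsilon\le0.64\,d,\qquad
\nu\le0.75\,d .
\end{equation}

\medskip\noindent{\it Step 1: the photon cloud.}
We write $a(\xi)\Psi=Z+Y$ with $Z=\rho\Delta^{-1}PS\Psi$, so that
$\|Z\|\le\rho r/2\Delta$. By (\ref{pull}),
\[
(K_k+r)Y=\rho\,e_j\cdot u\,\Psi+\rho P^\perp S\Psi+k\cdot u\,Z .
\]
Here $\|P^\perp S\Psi\|=\frac r2\sqrt{1-s^2}\le r\sqrt w$. Hence (\ref{uP}) gives
\[
\|R_0^{-1/2}Y\|\le\rho\Big(\sqrt{T\Delta/r}+\sqrt r\,\big(\sqrt w+\half\sqrt T\big)\Big),
\]
and therefore
\begin{equation}\label{z}
z:=\Big(\int\|R_0^{-1/2}Y\|^2\frac{d\xi}r\Big)^{1/2}
\le(\sqrt{2.5}+0.64+0.5)\sqrt\epsilon\,d\le2.73\sqrt\epsilon\,d .
\end{equation}
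Note that $\int\|Y\|^2d\xi\le z^2$. Applying $P$ to the equation for $Y$ gives
$\Delta PY=P\,k\cdot u\,Y$, whence
\begin{equation}\label{PY}
\|PY\|\le\nu\,(r/\Delta)\,\|Y\| .
\end{equation}

\medskip\noindent{\it Step 2: the resolvent vectors.}
Let $n=(0,0,1)$ or $n=(1,i,0)/\sqrt2$, and let $u_n=\sum_in_iu_i$ and
$k_n=\sum_in_ik_i$. We take $\zeta=u_n\Psi$. Then $T_n=\|K^{-1/2}\zeta\|^2$ is
$T$ or $T_+$, respectively. The vector $\chi_\lambda$ is odd under reflection, so
$P_0\chi_\lambda=0$ and $PS\chi_\lambda=0$. Put
\[
\Phi=-\rho\,(n\cdot e_j)\Psi-k_nZ\in P\HH,\qquad
\Theta=(\Delta+\lambda)^{-1}\Phi,\qquad W=a(\xi)\chi_\lambda-\Theta .
\]
The leading term is $\tau_n=\tn\Theta^2=\int\Delta^{-1}\|\Phi\|^2d\xi$. We use
$PSP=-\frac i2s\,\Sigma\cdot(k\wedge e_j)$, sum over $j$ and average over the
directions of $k$. With $y=r^2/2\Delta=1-r/\Delta$ the result is
\begin{equation}\label{tau}
\tau_n=\frac13\int\frac{\rho^2}\Delta\,(1-\iota sy+s^2y^2)\,d\xi,
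\end{equation}
where $\iota=0$ for the first choice of $n$ and $\iota=1$ for the second. Since
$0\le s\le1$ and $(1-y)(1+y^2)\le1$, we have $\tau_n\le\frac23\epsilon$ and
$\sqrt{\tau_n}\le0.91\,d$.

From (\ref{comm}) and (\ref{pullchi}),
\begin{equation}\label{W}
(K_k+r+\lambda)W=k\cdot u\,\Theta+u_nZ+(u_n-k_n)Y+\rho\,G\chi_\lambda .
\end{equation}
We apply $R_\lambda$ and estimate the four terms in $\tn\cdot$. For complex $n$
the bounds (\ref{vel}) and (\ref{uP}) on the norms hold with an extra factor
$\sqrt2$. The first term is at most $\nu\sqrt{\tau_n}$. By (\ref{int}) and
(\ref{uP}) the second is at most $\sqrt{TM_0/2}$. By (\ref{int}) and (\ref{vel})
the third is at most $z$. By (\ref{theta}) the fourth is at most
$\theta\sqrt{T_n}$. Thus
\[
\tn W\le(0.607+0.708+2.73+2)\sqrt\epsilon\,d\le6.05\sqrt\epsilon\,d .
\]
The component of $W$ in $P\HH$ is smaller. Applying $P$ to (\ref{W}) gives
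\[
(\Delta+\lambda)PW=P\,k\cdot u\,W+Pu_nY-k_nPY+\rho P\,e_j\cdot u\,\chi_\lambda .
\]
We divide by $\Delta+\lambda$. For the second term we use the adjoint of
(\ref{uP}). For the third we use (\ref{PY}) and $r^4/\Delta^3\le8/27<0.55^2$. For
the fourth we use $\|P\,e_j\cdot u\,\chi_\lambda\|\le\sqrt{TT_n}$. This yields
\[
\tn{PW}\le\nu\tn W+\sqrt2\,d\,z+0.55\,\nu z+\sqrt{2\epsilon}\;d^2 .
\]
By (\ref{PP0}), (\ref{etanu}) and (\ref{z}),
\begin{align*}
\gamma&:=\tn{P_0W}\le\tn{PW}+\eta\tn W\le(8.41+4.99+1.42)\sqrt\epsilon\,d^2
\le15\sqrt\epsilon\,d^2,\\
\beta&:=\tn{(1-P_0)a(\xi)\chi_\lambda}\le\tn W+\eta\sqrt{\tau_n}
\le6.6\sqrt\epsilon\,d .
\end{align*}
We apply (\ref{sandwich}) to $\chi_\lambda$ and integrate over $\lambda$:
\begin{equation}\label{Tn}
c^2\tau_n-2\gamma\sqrt{\tau_n}\ \le\ T_n\ \le\ (\sqrt{\tau_n}+\gamma)^2+\half\beta^2 .
\end{equation}

\medskip\noindent{\it Step 3: the value of $d$.}
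First, $\sqrt{T_n}\le\sqrt{\tau_n}+\tn W\le0.82\sqrt\epsilon+0.3\,d$ for both
choices of $n$. So $d\le1.2\sqrt\epsilon$. Then $\gamma\le0.042\,d$ and
$\beta\le0.319\,d$, and (\ref{Tn}) gives $T_n\le0.96\,d^2$ for both choices.
Hence $d=0.9\sqrt\epsilon$. Consequently $T,T_+\le0.81\epsilon$ and
\begin{equation}\label{mass}
0\le m^*-1\le1.63\,\epsilon .
\end{equation}
Moreover $\eta\le0.576\sqrt\epsilon$, $w\le\eta^2\le\epsilon/3$,
$z\le2.46\,\epsilon$, $\gamma\le12.15\,\epsilon^{3/2}$ and
$\beta\le5.94\,\epsilon$.

Let $\tau$ be the right side of (\ref{tau}) at $\iota=s=1$. For $\iota=1$ we have
$|\tau_n-\tau|\le2w\cdot\frac23\epsilon\le0.45\,\epsilon^2$. Also
$2\gamma\sqrt{\tau_n}\le19.85\,\epsilon^2$, $\gamma^2\le0.35\,\epsilon^2$,
$\half\beta^2\le17.65\,\epsilon^2$ and $(1-c^2)\tau_n\le0.23\,\epsilon^2$. So
(\ref{Tn}) gives
\begin{equation}\label{Tplus}
-20.6\,\epsilon^2\le T_+-\tau\le38.3\,\epsilon^2 .
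\end{equation}

\medskip\noindent{\it Step 4: the spin flip probability.}
Let $p_\downarrow=\half(1-\sigma_3)$. We apply (\ref{sandwich}) to
$\phi=p_\downarrow\Psi$. Here $\|\phi\|^2=w$ and
$a(\xi)\phi=p_\downarrow(Z+Y)$. The leading term is
\[
\int\|P_0p_\downarrow Z\|^2d\xi=c^2s^2w_1,\qquad
w_1=\frac13\int\frac{\rho^2}\Delta\,y\,d\xi\le\frac\epsilon6,
\]
and $1-\frac53\epsilon\le c^2s^2\le1$. By (\ref{PY}) and (\ref{PP0}) the
$L^2(d\xi)$ norm of $P_0Y$ is at most $(\nu+\eta)z\le3.06\,\epsilon^{3/2}$. That
of $(1-P_0)(Z+Y)$ is at most $\half\eta\sqrt\epsilon+z\le2.75\,\epsilon$. As in
(\ref{Tn}) we conclude that
\begin{equation}\label{w}
-2.8\,\epsilon^2\le w-w_1\le6.4\,\epsilon^2 .
\end{equation}

\medskip\noindent{\it Step 5: conclusion.}
The leading terms combine to a square,
\[
2(\tau-w_1)=\frac23\int\frac{\rho^2}\Delta\,(1-y)^2\,d\xi
=\frac23\int\frac{\rho^2r^2}{\Delta^3}\,d\xi=a_1 .
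\]
By (\ref{Tplus}) and (\ref{w}), $2(T_+-w)-a_1$ lies between $-54\,\epsilon^2$ and
$82.2\,\epsilon^2$. By (\ref{mass}) and $|T_+-w|\le0.81\,\epsilon$, the factor
$m^*$ in (\ref{defg}) changes this by at most $2.7\,\epsilon^2$. The theorem
follows.
\qed

\begin{thebibliography}{99}

\bibitem{AFGG} L. Amour, J. Faupin, B. Gr\'ebert and J.-C. Guillot, On the
infrared problem for the dressed non-relativistic electron in a magnetic field,
Contemp. Math. 500 (2009), 1--24.

\bibitem{BCFFS} V. Bach, T. Chen, J. Faupin, J. Fr\"ohlich and I. M. Sigal,
Effective dynamics of an electron coupled to an external potential in
non-relativistic QED, Ann. Henri Poincar\'e 14 (2013), 1573--1597.

\bibitem{BCFS} V. Bach, T. Chen, J. Fr\"ohlich and I. M. Sigal, The renormalized
electron mass in non-relativistic quantum electrodynamics, J. Funct. Anal. 243
(2007), 426--535.

\bibitem{Ch} T. Chen, Infrared renormalization in non-relativistic QED and
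scaling criticality, J. Funct. Anal. 254 (2008), 2555--2647.

\bibitem{FP} J. Fr\"ohlich and A. Pizzo, Renormalized electron mass in
nonrelativistic QED, Commun. Math. Phys. 294 (2010), 439--470.

\bibitem{Fu} S. Futakuchi, The effective mass of the Pauli-Fierz electron: a
cutoff-independent lower bound and the breakdown of mass renormalization,
arXiv:2610.34125.

\bibitem{GLL} M. Griesemer, E. H. Lieb and M. Loss, Ground states in
non-relativistic quantum electrodynamics, Invent. Math. 145 (2001), 557--595.

\bibitem{GK} H. Grotch and E. Kazes, Nonrelativistic quantum mechanics and the
anomalous part of the electron $g$ factor, Am. J. Phys. 45 (1977), 618--623.

\bibitem{HaS} D. Hasler and O. Siebert, Ground states for translationally
invariant Pauli-Fierz models at zero momentum, arXiv:2007.01250.

\bibitem{HS} F. Hiroshima and H. Spohn, Ground state degeneracy of the
Pauli-Fierz Hamiltonian with spin, Adv. Theor. Math. Phys. 5 (2001),
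1091--1104; arXiv:math-ph/0205018.

\bibitem{KV} C. Kipnis and S. R. S. Varadhan, Central limit theorem for additive
functionals of reversible Markov processes and applications to simple
exclusions, Commun. Math. Phys. 104 (1986), 1--19.

\bibitem{LMS} M. Loss, T. Miyao and H. Spohn, Kramers degeneracy theorem in
nonrelativistic QED, Lett. Math. Phys. 89 (2009), 21--31.

\bibitem{Lu} J. M. Luttinger, A note on the magnetic moment of the electron,
Phys. Rev. 74 (1948), 893--898.

\bibitem{LK} J. M. Luttinger and W. Kohn, Motion of electrons and holes in
perturbed periodic fields, Phys. Rev. 97 (1955), 869--883.

\bibitem{Ma} O. Matte, Pauli-Fierz type operators with singular electromagnetic
potentials on general domains, Math. Phys. Anal. Geom. 20 (2017), Art. 18.

\bibitem{PST} G. Panati, H. Spohn and S. Teufel, Space-adiabatic perturbation
theory in quantum dynamics, Phys. Rev. Lett. 88 (2002), 250405.

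\bibitem{Sp} H. Spohn, Dynamics of Charged Particles and Their Radiation Field,
Cambridge University Press, 2004.

\end{thebibliography}
\end{document}
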